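\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[in]{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\roman*.},ref={(\roman*)}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\spn}{span}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eq}{\mathrm{eq}}
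\newcommand{\df}{\stackrel{\text{def}}{=}}

\title{On the length of oligomorphic permutation modules\\
and types of vectors modulo lower-order data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\omega$-categorical structure $M$ has only finitely many invariant sets of $n$-tuples. The linear version of this fact is much less clear: must the chains of invariant subspaces of the vector space $\FF[M^n]$ have bounded length? This is the \emph{finite length property}. It was recently proved for free amalgamation classes whose relations have arity at most two.

We assign \emph{types} to vectors, by analogy with the way Coregliano and Towsner stratify an exchangeable structure by arity. We show that $M$ has the finite length property over every field whenever its lattice of algebraically closed sets of imaginaries is meet-semidistributive. This settles the problem for free amalgamation classes of every arity, for all $\omega$-categorical structures with no algebraicity and weak elimination of imaginaries, and for all simple finitely homogeneous structures.

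We also construct an $\omega$-categorical structure $M$ for which $\FF[M]$ has an infinite ascending chain of invariant subspaces over every field. This gives a negative answer to a question going back to Camina and Evans.
\end{abstract}

\section{Introduction}

Fix a countably infinite structure $M$ with automorphism group $G$, a field $\FF$ and a positive integer $n$. From these we obtain:
\begin{itemize}
\item the vector space $\FF[M^n]$ of finite formal linear combinations of $n$-tuples,
\item an action of $G$ on this space, which permutes the tuples,
\item the \emph{submodules} of $\FF[M^n]$, that is, its $G$-invariant subspaces.
\end{itemize}
We always assume that $G$ is \emph{oligomorphic}, meaning that it has finitely many orbits on $M^n$ for each $n$. For a countable language, this says that $M$ is $\omega$-categorical. The structure has the \emph{finite length property} over $\FF$ if, for each $n$, the chains of submodules of $\FF[M^n]$ have bounded length.

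\begin{example}[The Pure Set]\label{ex:pure}
Let $M$ have no structure, let $v\in\FF[M]$ be non-zero, and let $a$ be a point that occurs in $v$. Some permutation $g$ sends $a$ to a new point $a'$ and fixes the other points of $v$, so $v-gv$ is a non-zero multiple of $a-a'$. Hence every non-zero submodule contains the space $K_0$ of vectors with coefficient sum zero, and $\FF[M]$ has length two.
\end{example}

\begin{example}[The Binary Vector Space]\label{ex:vector}
Let $M$ be the vector space of countable dimension over $\FF=\FF_2$. Then $\FF[M]$ is a group algebra, and the powers of its augmentation ideal form an infinite descending chain of submodules. The previous argument fails because $a$ cannot be moved while $b$ and $a+b$ stay fixed.
\end{example}

Two questions have guided the subject; see Evans~\cite{Eva26}. The first goes back to the work of Camina and Evans~\cite{CE91}. The second has gained importance through its use in the theory of weighted register automata~\cite{BFKM24,YBK26}.
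\begin{enumerate}[label={(\arabic*)},ref={(\arabic*)}]
\item\label{q:acc} Does $\FF[M^n]$ satisfy the ascending chain condition for every $\omega$-categorical $M$?
\item\label{q:length} Does $M$ have the finite length property whenever it is \emph{finitely homogeneous}, that is, homogeneous in a finite relational language?
\end{enumerate}
The finite length property is known for the pure set and for $(\mathbb{Q},<)$~\cite{CE91,BFKM24}. The strongest results we know of are those of Yang, Boja\'nczyk and Klin~\cite{YBK26}. They prove it in characteristic zero for structures approximated by finite substructures with few orbits. They also prove it over every field for limits of free amalgamation classes with unary and binary relations, possibly expanded by a generic order. Evans~\cite{Eva26} gives a criterion for membership in a submodule when $M$ is a Ramsey structure.\footnote{The bibliography of~\cite{YBK26} also lists unpublished notes of Evans on infinite permutation modules, which we have not seen.}

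We remove the restriction on arity from the free amalgamation theorem, and we do so through a criterion that does not mention amalgamation. The criterion also answers Question~\ref{q:length} positively for all structures with a simple theory. We then answer Question~\ref{q:acc} negatively. Question~\ref{q:length} in full generality remains open.

\medskip

The notion of type in our positive results is loosely modeled on one from exchangeability. Coregliano and Towsner~\cite{CT24} study which low-arity variables can be dropped from an Aldous--Hoover representation. They replace the raw data of a tuple by a \emph{type}, defined with the help of auxiliary vertices and designed to sort information by arity. They then ask how types on different tuples amalgamate, and build a new representation by choosing the types directly.

To see why this should bear on modules, let $\FF$ be finite and let $K\subseteq\FF[M^n]$ be a submodule. The annihilator of $K$ is a compact group of arrays $M^n\to\FF$. Its Haar measure is a $G$-invariant random array, and $\FF[M^n]/K$ is the space of linear observables of that array. We assign types to these observables, over an arbitrary field. None of the theorems of~\cite{CT24} is needed.

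What should the type of a vector $v$ at a finite set $A$ be? A first attempt is to keep the terms of $v$ whose tuples contain $A$. This depends on how $v$ is written: in the quotient $\FF[M]/K_0$ of Example~\ref{ex:pure}, all points represent the same vector.

A second attempt is to study the vectors fixed by the stabilizer of $A$. This is intrinsic, but it does not pass well between a module and its quotients. For instance, $\FF[M]/K_0$ has a non-zero $G$-fixed vector and $\FF[M]$ has none.

The definition that works discards the lower-order data. Call a vector lower-order at $A$ if its support does not contain $A$. The \emph{$A$-type} of $v$ is its class modulo the span of such vectors. Moving points to auxiliary positions, as in Example~\ref{ex:pure}, shows that taking $A$-types is an exact functor. This functor is a relative of the derivative of an FI-module, which drives a similar induction in~\cite{CEFN14}.

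As in~\cite{CT24}, one cannot expect types to amalgamate without some obstruction.

\begin{example}[Coefficient Sum Zero]
In the module $K_0$, the $\{a\}$-type of a vector is its coefficient at $a$. Prescribed types at finitely many points, with type zero elsewhere, are realized by a vector of $K_0$ only when they sum to zero.
\end{example}

Here the obstruction has lower order than the types themselves, and this is a general fact. Sending a vector to its types at one top-level orbit gives a map whose kernel and cokernel have no types at that orbit. This suggests an induction, but we do not yet know that the kernel is finitely generated. We therefore prove a stronger statement: every surjection between finitely generated modules has a linear section, usually not equivariant, that sends short vectors to short vectors.

\subsection{Organization}

Section~\ref{sec:basic} contains the definitions and the main theorems, and Section~\ref{sec:supports} establishes the finiteness properties of supports.

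Section~\ref{sec:types} introduces types and proves their exactness (Proposition~\ref{prop:exact}). Section~\ref{sec:amalg} proves weak amalgamation (Proposition~\ref{prop:amalg}).

Section~\ref{sec:bounded} develops bounded sections, and Section~\ref{sec:length} combines them with types to obtain finite length.

Section~\ref{sec:examples} verifies our hypothesis for the structures named above, and Section~\ref{sec:orders} bounds the length explicitly.

Section~\ref{sec:counter}, which is independent of the others, gives the counterexample to Question~\ref{q:acc}. Section~\ref{sec:conc} lists some open problems.

\section{Notation, basic definitions and main theorems}\label{sec:basic}

Throughout, $\FF$ is an arbitrary field and $G$ is an oligomorphic permutation group on a countably infinite set $M$. For a finite $S\subseteq M$, we write $G_{(S)}$ for the pointwise stabilizer of $S$. A subgroup is \emph{open} if it contains some $G_{(S)}$. Open subgroups are again oligomorphic.

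\subsection{Smooth sets and modules}

A $G$-set is \emph{smooth} if the stabilizer $G_x$ of each of its points is open. It is \emph{orbit-finite} if it is smooth and has finitely many orbits. Every smooth orbit is a quotient of an orbit of tuples. Hence finite products of orbit-finite sets are orbit-finite, and an orbit-finite set stays orbit-finite for every open subgroup. In particular, an open subgroup has finitely many double cosets, so only finitely many subgroups contain it.

A \emph{module} is an $\FF[G]$-module that is smooth as a $G$-set. It is finitely generated exactly when it is a quotient of $\FF[X]$ for some orbit-finite $X$. A module has finite length exactly when it satisfies both chain conditions.

\subsection{The lattice of supports}

Two open subgroups are \emph{commensurable} if their intersection has finite index in both. Let $\cL=\cL(G)$ be the set of commensurability classes $[U]$ of open subgroups, ordered by
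\[
  [U]\le[V]\iff U\cap V\text{ has finite index in }V.
\]
Its least element is $0\df[G]$, joins are given by $[U]\vee[V]=[U\cap V]$, and $G$ acts on it by conjugation. The \emph{support} of a point $x$ of a smooth $G$-set is $\supp x\df[G_x]$. Thus $\supp x\le[U]$ if and only if the orbit $Ux$ is finite.

Lemma~\ref{lem:supports} shows that each element of $\cL$ has finitely many elements below it. So $\cL$ is a lattice, and each $A\in\cL$ has a finite \emph{height}, the length of the longest chain from $0$ to $A$. We say that $B$ \emph{covers} $A$ if $A<B$ and nothing lies strictly between them.

When $G=\Aut(M)$, the open subgroups are the stabilizers of imaginaries, and $\cL$ is the lattice of finitely generated algebraically closed subsets of $M^{\eq}$. On a first reading, one may keep in mind the case in which $\cL$ is the lattice of finite subsets of $M$.

\begin{definition}
The group $G$ is \emph{semidistributive} if, for all $A,C,D\in\cL$,
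\[
  A\wedge C=A\wedge D\implies A\wedge(C\vee D)=A\wedge C.
\]
An $\omega$-categorical structure is semidistributive if its automorphism group is.
\end{definition}

Distributive lattices satisfy this law, and the lines spanned by $a$, $b$ and $a+b$ in Example~\ref{ex:vector} violate it. For an open subgroup $U$ we have $\cL(U)=\{A\in\cL\mid A\ge[U]\}$, so open subgroups of semidistributive groups are semidistributive.

\subsection{Main theorems}

\begin{theorem}\label{thm:length}
If $G$ is semidistributive, then every finitely generated module has finite length. In particular, every structure interpretable, with finitely many parameters, in a semidistributive $\omega$-categorical structure has the finite length property over every field.
\end{theorem}

A Fra\"iss\'e class has \emph{free amalgamation} if it is closed under amalgams that make no new identifications and add no new tuples to any relation. Its \emph{generically ordered} limit is the Fra\"iss\'e limit of all linear orderings of its members.

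\begin{theorem}\label{thm:examples}
The following structures are semidistributive, and so have the finite length property over every field.
\begin{enumerate}
\item\label{ex:wei} Every $\omega$-categorical structure with no algebraicity and weak elimination of imaginaries.
\item\label{ex:free} The limit of any free amalgamation class in a finite relational language, and its generically ordered limit.
\item\label{ex:poset} The generic partial order, and the Urysohn space with distances $\{0,1,\ldots,d\}$ for any $d\ge1$.
\item\label{ex:simple} Every finitely homogeneous structure with a simple theory.
\end{enumerate}
\end{theorem}

The structures in item~\ref{ex:wei} are those for which Jahel and Tsankov~\cite{JT22} proved a de~Finetti theorem. Item~\ref{ex:free} includes the random hypergraphs and the generic tetrahedron-free $3$-hypergraph.

A topological group is \emph{extremely amenable} if each of its continuous actions on a non-empty compact Hausdorff space has a fixed point. Such a subgroup gives a bound on the length that is independent of the field.

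\begin{theorem}\label{thm:bound}
Let $G$ be semidistributive, and let $H\le G$ be oligomorphic and extremely amenable in the topology of pointwise convergence. For every orbit-finite $X$, the length of $\FF[X]$ is at most the number of $H$-orbits on
\[
  \{(x,A)\in X\times\cL\mid A\le\supp x\}.
\]
If $X$ is an orbit of injective $n$-tuples in the limit of a free amalgamation class in a finite relational language, then the length lies between $2^n$ and $2^nn!$. For the generically ordered limit, it is exactly $2^n$.
\end{theorem}

Without any hypothesis, even the ascending chain condition fails.

\begin{theorem}\label{thm:counter}
There is a transitive $\omega$-categorical structure $M$ such that, over every field $\FF$, the module $\FF[M]$ contains an infinite direct sum of non-zero submodules. In particular, it satisfies neither chain condition.
\end{theorem}

Table~\ref{tab:proofs} shows where each theorem is proved.

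\begin{table}[htb]
\centering
\begin{tabular}{l@{\hspace{4em}}l}
Result & Proved in\\
\hline\hline
Theorem~\ref{thm:length}, ascending chains & Proposition~\ref{prop:acc}\\
Theorem~\ref{thm:length}, descending chains & Proposition~\ref{prop:dcc}\\
\hline
Theorem~\ref{thm:examples} & Propositions~\ref{prop:examples} and~\ref{prop:simple}\\
Theorem~\ref{thm:bound} & Propositions~\ref{prop:upper} and~\ref{prop:free}\\
Theorem~\ref{thm:counter} & Proposition~\ref{prop:counter}
\end{tabular}
\caption{Guide to the proofs.}\label{tab:proofs}
\end{table}

\section{Supports}\label{sec:supports}

This section collects the facts about $\cL$ that hold for every oligomorphic group. They are familiar properties of algebraic closure, which we prove in the language of groups. We write $G_A$ for the stabilizer of $A\in\cL$.

\begin{lemma}\label{lem:supports}
Let $A,B,C\in\cL$.
\begin{enumerate}
\item\label{s:finite} In an orbit-finite set, only finitely many points $x$ satisfy $\supp x\le A$.
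\item\label{s:self} The group $G_A$ is open and $[G_A]=A$. Thus $\cL$ is a smooth $G$-set, and $\supp A=A$.
\item\label{s:move} If $U$ is open and $B\not\le[U]$, then $B\not\le gC$ for some $g\in U$.
\item\label{s:down} Only finitely many elements of $\cL$ lie below $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=[V]$. The points in item~\ref{s:finite} form the finite $V$-orbits, and $V$ has only finitely many orbits.

\medskip

For item~\ref{s:self}, we have $V\le G_A$. Every point of $G_A/V\subseteq G/V$ has support $A$, so $G_A/V$ is finite by item~\ref{s:finite}.

\medskip

For item~\ref{s:move}, the orbit $UB$ is infinite by item~\ref{s:self}. By item~\ref{s:finite}, only finitely many elements of $GB$ lie below $C$. So $g^{-1}B\not\le C$ for some $g\in U$.

\medskip

For item~\ref{s:down}, let $X=GC$. The orbits of an open normal subgroup of $G_C$ define a $G_C$-invariant equivalence relation on $X$, and there are only finitely many such relations. Since these subgroups are closed under finite intersections, one of them, say $W$, gives the finest relation.

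Now let $B\le C$ and put $Y=G_BC\subseteq X$. The group $G_B\cap G_C$ is open and has finite index in $G_C$, so it contains an open normal subgroup of $G_C$. Hence $Y$ is a union of $W$-orbits, which leaves finitely many possibilities for $Y$.

It remains to recover $B$ from $Y$. The setwise stabilizer $G_Y$ contains $G_B$. If $g\in G_Y$, then $g^{-1}C=hC$ for some $h\in G_B$. Thus $gh\in G_C$, and $gB=ghB$ lies in the finite set $G_CB$. So $G_B$ has finite index in $G_Y$, and $B=[G_Y]$.
\end{proof}

For vectors in a module, we will use without comment that
\[
  \supp(v+w)\le\supp v\vee\supp w,\qquad \supp(gv)=g\supp v,\qquad \supp f(v)\le\supp v,
\]
where $g\in G$ and $f$ is a homomorphism.

\section{Types}\label{sec:types}

We now define types and prove that they behave well with respect to submodules and quotients. From here through Section~\ref{sec:length}, the group $G$ is semidistributive.

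\begin{definition}
For a module $N$ and $A\in\cL$, let
\[
  L_A(N)\df\spn\{v\in N\mid A\not\le\supp v\},\qquad T_A(N)\df N/L_A(N).
\]
We call $L_A(N)$ the \emph{lower-order part} of $N$ at $A$. The image $\tau_A(v)\in T_A(N)$ of a vector $v$ is its \emph{$A$-type}.
\end{definition}

We have $T_0(N)=N$, and $L_A(N)\subseteq L_B(N)$ when $A\le B$. Homomorphisms preserve lower-order parts, and $gL_A(N)=L_{gA}(N)$. So $T_A$ is a functor from modules for $G$ to modules for $G_A$, and each $g\in G$ induces a bijection $T_A(N)\to T_{gA}(N)$.

For permutation modules, the definition agrees with the first attempt from the introduction.

\begin{lemma}\label{lem:blocks}
Suppose that $N=\bigoplus_{i\in I}V_i$, where $I$ is a smooth $G$-set, $gV_i=V_{gi}$, and each vector of $V_i$ has a finite $G_i$-orbit. Then $L_B(N)$ is the sum of the $V_i$ with $B\not\le\supp i$. In particular, for a smooth $G$-set $X$,
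\[
  T_B(\FF[X])=\FF[X_B],\qquad\text{where }X_B\df\{x\in X\mid B\le\supp x\}.
\]
\end{lemma}

\begin{proof}
A vector of $V_i$ has support at most $\supp i$, which gives one inclusion. For the other, let $v=\sum_iv_i$ with $B\not\le\supp v$. The group $G_v$ permutes the finitely many $i$ with $v_i\ne0$. Each such $i$ therefore satisfies $\supp i\le\supp v$, and hence $B\not\le\supp i$.
\end{proof}

The next lemma is the only place where semidistributivity is used directly.

\begin{lemma}\label{lem:step}
Suppose that $B$ covers $A$. Then every $v\in L_B(N)$ can be written as $v=u+w$, where $u\in L_A(N)$ and $B\not\le A\vee\supp w$.
\end{lemma}

\begin{proof}
Write $v=\sum_iv_i$ with $B\not\le\supp v_i$. Let $u$ be the sum of the terms with $A\not\le\supp v_i$, and let $w$ be the sum of the others. Each term of $w$ satisfies $B\wedge\supp v_i=A$, because $B$ covers $A$. Let $C$ be the join of $A$ and the supports of these terms. By semidistributivity, $B\wedge C=A$. Since $A\vee\supp w\le C$, the claim follows.
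\end{proof}

\begin{proposition}\label{prop:exact}
For every $B\in\cL$, the functor $T_B$ is exact.
\end{proposition}

\begin{proof}
Let $K\subseteq N$ be a submodule. It suffices to show that $L_B(N)$ maps onto $L_B(N/K)$, and that $K\cap L_B(N)=L_B(K)$.

For the first assertion, take $q\in N/K$ with $B\not\le\supp q$, and let $v\in N$ be a lift. Lemma~\ref{lem:supports}\ref{s:move} gives $g\in G_q$ with $B\not\le\supp(gv)$. Then $gv$ is a lift of $q$ in $L_B(N)$.

\medskip

We prove the second assertion by induction on the height of $B$. It is trivial for $B=0$, so suppose that $B$ covers some $A$. Let $v\in K\cap L_B(N)$, and write $v=u+w$ as in Lemma~\ref{lem:step}. The group $U=G_A\cap G_w$ has class $A\vee\supp w$. So Lemma~\ref{lem:supports}\ref{s:move} gives $g\in U$ with $B\not\le\supp(gv)$, and in particular $gv\in L_B(K)$. Since $g$ fixes $w$ and preserves $L_A(N)$, the inductive hypothesis yields
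\[
  v-gv=u-gu\in K\cap L_A(N)=L_A(K)\subseteq L_B(K).
\]
Hence $v\in L_B(K)$. The reverse inclusion is clear.
\end{proof}

We finish the section by showing that types at the top level carry a finite amount of information.

\begin{lemma}\label{lem:top}
Suppose that $T_B(N)=0$ for every $B$ covering $A$. Then every element of $T_A(N)$ has a finite $G_A$-orbit. If $N$ is finitely generated, then $T_A(N)$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $t=\tau_A(v)$, and let $C\ge A$ be the class of the stabilizer of $t$ in $G_A$. Suppose that $C>A$, and choose $B\le C$ covering $A$. Then $v\in L_B(N)$, so we may write $v=u+w$ as in Lemma~\ref{lem:step}. Now $t=\tau_A(w)$ is fixed by $G_A\cap G_w$. This gives $B\le C\le A\vee\supp w$, a contradiction. So $C=A$, and the orbit of $t$ is finite.

If $N$ is finitely generated, then it is spanned by finitely many $G_A$-orbits, and each has a finite image in $T_A(N)$.
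\end{proof}

\section{Weak amalgamation of types}\label{sec:amalg}

The aim of this section is to compare a module with one in which the top-level types can be chosen freely. Proposition~\ref{prop:amalg} says that the two differ only in lower order.

\begin{definition}
The \emph{profile} of a module $N$ is $\Sigma(N)\df\{A\in\cL\mid T_A(N)\ne0\}$.
\end{definition}

The profile is $G$-invariant and closed downward, and it is empty only when $N=0$. If $N$ is spanned by an orbit-finite set $X$, then each $A\in\Sigma(N)$ lies below the support of a point of $X$. By Lemma~\ref{lem:supports}\ref{s:down}, the profile of a finitely generated module is therefore orbit-finite.

\begin{proposition}\label{prop:amalg}
Let $N\ne0$ be finitely generated, and let $\cO$ be the orbit of an element of maximal height in $\Sigma(N)$. Define
\[
  R\df\bigoplus_{A\in\cO}T_A(N),\qquad \theta(v)\df\bigl(\tau_A(v)\bigr)_{A\in\cO}\quad(v\in N).
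\]
Then $R$ is a finitely generated module with finite-dimensional summands $T_A(N)$, and $\theta\colon N\to R$ is a homomorphism. The profiles of $\ker\theta$ and $\coker\theta$ are contained in $\Sigma(N)\setminus\cO$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:top} applies to each $A\in\cO$. So the summands are finite-dimensional, and $G$ permutes them transitively. Hence $R$ is finitely generated, and it is clearly smooth. If $\tau_A(v)\ne0$, then $A\le\supp v$, which holds for only finitely many $A$. So $\theta$ takes values in $R$, and it is equivariant.

By Lemmas~\ref{lem:top} and~\ref{lem:blocks},
\[
  T_B(R)=\bigoplus_{A\in\cO,\ A\ge B}T_A(N).
\]
If $B\notin\Sigma(N)$, then this sum is empty because $\Sigma(N)$ is closed downward, so $T_B(R)=0=T_B(N)$. If $B\in\cO$, then its only term is $T_B(N)$, and $T_B(\theta)$ is the identity. In both cases $T_B(\theta)$ is bijective. By Proposition~\ref{prop:exact}, the functor $T_B$ then vanishes on $\ker\theta$ and on $\coker\theta$.
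\end{proof}

\section{Linear algebra interlude}\label{sec:bounded}

To use Proposition~\ref{prop:amalg} inductively, we need $\ker\theta$ to be finitely generated. Here we isolate a property that guarantees this and survives the induction. This section uses only that $G$ is oligomorphic.

\begin{definition}
A \emph{frame} of a finitely generated module $N$ is an orbit-finite invariant subset $X$ that spans $N$. We write $\|v\|_X$ for the least size of a subset of $X$ whose span contains $v$.

Let $N$ and $N'$ have frames $X$ and $X'$. A linear map $\sigma\colon N\to N'$, not necessarily equivariant, is \emph{bounded} if $\sup_{x\in X}\|\sigma x\|_{X'}<\infty$.
\end{definition}

Equivalently, there is a constant $c$ with $\|\sigma v\|_{X'}\le c\|v\|_X$ for all $v$. So sums and composites of bounded maps are bounded. Homomorphisms are bounded, since $\|\sigma x\|_{X'}$ is then constant on each orbit. Applying this to identity maps shows that boundedness does not depend on the frames.

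\begin{definition}
A finitely generated module $N$ is \emph{split} if there are an orbit-finite set $Y$ and bounded linear maps $\sigma\colon N\to\FF[Y]$ and $\rho\colon\FF[Y]\to N$ with $\rho\sigma=\id_N$.
\end{definition}

A direct sum of two split modules is split, and so is a retract of a split module by bounded maps.

\begin{lemma}\label{lem:Rsplit}
The module $R$ of Proposition~\ref{prop:amalg} is split.
\end{lemma}

\begin{proof}
Take a basis of one summand, of size $d$, and let $Y\subseteq R$ be the union of the orbits of its vectors. Then $Y$ is a frame, each of its elements lies in a single summand, and each summand has a basis contained in $Y$. Choose one such basis in every summand. Sending these vectors to the corresponding basis elements of $\FF[Y]$ defines a linear section $\sigma$ of the natural map $\FF[Y]\to R$. It satisfies $\|\sigma y\|_Y\le d$ for all $y\in Y$.
\end{proof}

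\begin{lemma}\label{lem:kernel}
Let $\pi\colon N\to Q$ be a surjective homomorphism with kernel $K$, where $N$ is finitely generated and $Q$ is split. Then $K$ is finitely generated. Moreover, $K$ is split if and only if $N$ is split.
\end{lemma}

\begin{proof}
Let $X$ be a frame of $N$, so that $\pi(X)$ is a frame of $Q$. Let $\sigma\colon Q\to\FF[Y]$ and $\rho\colon\FF[Y]\to Q$ witness that $Q$ is split. The vectors $\rho(y)$, for $y\in Y$, have bounded $\pi(X)$-norm, so they have preimages in $N$ of bounded $X$-norm. Choosing such preimages defines a bounded map $\widetilde\rho\colon\FF[Y]\to N$ with $\pi\widetilde\rho=\rho$. Then $s\df\widetilde\rho\sigma$ is a bounded section of $\pi$.

The map $r\df\id_N-s\pi$ is a linear projection onto $K$. There is an integer $c\ge1$ with $\|r(x)\|_X\le c$ for all $x\in X$.

The group $G$ has finitely many orbits on $X^c$. For a representative $(x_1,\ldots,x_c)$ of each orbit, choose a basis of the finite-dimensional space $K\cap\spn\{x_1,\ldots,x_c\}$. Let $Z\subseteq K$ be the union of the orbits of the finitely many chosen vectors. Every $k\in K$ with $\|k\|_X\le c$ lies in a translate of one of these spaces, and hence in the span of at most $c$ elements of $Z$.

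This applies to each $r(x)$, and these vectors span $K$. Therefore $Z$ is a frame of $K$, and $r$ is bounded as a map $N\to K$. Finally, $v\mapsto(r(v),\pi(v))$ and $(k,q)\mapsto k+s(q)$ are mutually inverse bounded maps between $N$ and $K\oplus Q$. The last assertion follows.
\end{proof}

\section{Finite length}\label{sec:length}

We can now prove Theorem~\ref{thm:length}, beginning with ascending chains.

\begin{proposition}[Theorem~\ref{thm:length}, ascending chains]\label{prop:acc}
Every finitely generated module is split, and all its submodules are finitely generated.
\end{proposition}

\begin{proof}
We prove that $N$ is split by induction on the number of orbits in $\Sigma(N)$. The zero module is split. Otherwise, let $\theta\colon N\to R$ be as in Proposition~\ref{prop:amalg}.

The module $\coker\theta$ is finitely generated and has a smaller profile, so it is split. Since $R$ is split by Lemma~\ref{lem:Rsplit}, applying Lemma~\ref{lem:kernel} to $R\to\coker\theta$ shows that $\im\theta$ is split.

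Now apply Lemma~\ref{lem:kernel} to $N\to\im\theta$. It shows that $\ker\theta$ is finitely generated. This kernel also has a smaller profile, so it is split. By the same lemma, $N$ is split.

\medskip

If $K\subseteq N$ is any submodule, then $N/K$ is finitely generated and therefore split. By Lemma~\ref{lem:kernel}, $K$ is finitely generated.
\end{proof}

\begin{proposition}[Theorem~\ref{thm:length}, descending chains]\label{prop:dcc}
For every orbit-finite $X$, the module $\FF[X]$ satisfies the descending chain condition.
\end{proposition}

\begin{proof}
We induct on the maximal height $h$ of the support of a point of $X$, for all semidistributive groups at once. If $h=0$, then $X$ is finite. Suppose that $h>0$, and let $K_1\supseteq K_2\supseteq\cdots$ be submodules of $\FF[X]$.

Let $A$ cover $0$. By Lemma~\ref{lem:blocks}, we have $T_A(\FF[X])=\FF[X_A]$. The set $X_A$ is orbit-finite for the semidistributive group $G_A$, and in $\cL(G_A)$ the supports of its points have height at most $h-1$. By Proposition~\ref{prop:exact}, the $T_A(K_i)$ form a descending chain of $G_A$-submodules of $\FF[X_A]$. By induction, this chain stabilizes.

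Conjugate elements $A$ give chains that stabilize at the same index, and $X_A$ is non-empty for only finitely many orbits of $A$. After discarding finitely many terms, we may therefore assume that $T_A(K_1/K_i)=0$ for all $i$ and all $A$ covering $0$. By Lemma~\ref{lem:top}, every vector of $K_1/K_i$ has a finite $G$-orbit.

By Proposition~\ref{prop:acc}, $K_1$ has finitely many generators $v_1,\ldots,v_m$. Let $U$ be an open subgroup fixing all of them. Let $G'$ be the intersection of the finitely many subgroups of finite index that contain $U$. Then $G'$ has finite index and fixes the image of each $v_j$ in each $K_1/K_i$. Hence
\[
  \dim(K_1/K_i)\le m\,[G:G']\qquad\text{for all }i,
\]
and the chain stabilizes.
\end{proof}

Every finitely generated module is a quotient of some $\FF[X]$, so these propositions prove the first assertion of Theorem~\ref{thm:length}. For the second, let $M'$ be interpreted in $M$ over a finite set $S$. The semidistributive group $G_{(S)}$ acts on $M'$ by automorphisms, and $(M')^n$ is orbit-finite for it. Every $\Aut(M')$-submodule of $\FF[(M')^n]$ is a $G_{(S)}$-submodule, so chains of them have bounded length.

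\section{Semidistributive structures}\label{sec:examples}

This section proves Theorem~\ref{thm:examples}. In its first three items, $\cL$ is just the lattice of finite subsets of $M$. The following standard criterion detects this.

\begin{lemma}\label{lem:primitive}
Suppose that, for every finite $S\subseteq M$, each orbit of $G_{(S)}$ on $M\setminus S$ is infinite and is acted on primitively. Then $S\mapsto[G_{(S)}]$ is an isomorphism from the lattice of finite subsets of $M$ onto $\cL$.
\end{lemma}

\begin{proof}
Since the orbits are infinite, $[G_{(S)}]\le[G_{(S')}]$ holds exactly when $S\subseteq S'$. For surjectivity, let $U$ be open, and let $\cC$ be the upward closed family of finite sets $S$ with $G_{(S)}\le U$.

Suppose that $a,b\notin S$ are distinct and that $S\cup\{a\}$ and $S\cup\{b\}$ belong to $\cC$. By primitivity, $G_{(S\cup\{a\})}$ is a maximal subgroup of $G_{(S)}$. It does not contain $G_{(S\cup\{b\})}$, which moves $a$. So these two groups generate $G_{(S)}$, and $S\in\cC$.

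Now let $S_1,S_2\in\cC$. By downward induction, every $S$ between $S_1\cap S_2$ and $S_1\cup S_2$ lies in $\cC$. Indeed, either $S$ contains $S_1$ or $S_2$, or it omits some $a\in S_1\setminus S_2$ and some $b\in S_2\setminus S_1$, and the previous paragraph applies.

Thus $\cC$ has a least element $S$. The group $U$ preserves $\cC$, so it stabilizes $S$ setwise. Hence $[U]=[G_{(S)}]$.
\end{proof}

\begin{proposition}[Theorem~\ref{thm:examples}\ref{ex:wei}--\ref{ex:poset}]\label{prop:examples}
For the structures in items~\ref{ex:wei}--\ref{ex:poset}, the map $S\mapsto[G_{(S)}]$ identifies $\cL$ with the lattice of finite subsets of $M$.
\end{proposition}

\begin{proof}
In item~\ref{ex:wei}, every imaginary is interalgebraic with a finite subset of $M$, and these subsets are algebraically closed in $M$. This is the assertion.

In the other cases we apply Lemma~\ref{lem:primitive}. All the classes have disjoint amalgamation, so an orbit $P$ of $G_{(S)}$ on $M\setminus S$ is infinite. Let $\sim$ be a $G_{(S)}$-invariant equivalence relation on $P$, and suppose that $a\sim a'$ with $a\ne a'$. We show that $\sim$ has a single class.

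\medskip

In item~\ref{ex:free}, call distinct $b,b'\in P$ \emph{free} if no related tuple inside $S\cup\{b,b'\}$ contains both, ignoring the added order if there is one. By homogeneity, all unordered free pairs lie in one orbit of $G_{(S)}$.

Freely amalgamating two copies of $S\cup\{a,a'\}$ over $S\cup\{a'\}$ produces $a''\sim a'$ such that $a$ and $a''$ are free. So all free pairs are equivalent. Given $b,b'\in P$, freely amalgamating $S\cup\{b,b'\}$ with a copy of $S\cup\{b\}$ over $S$ produces a point of $P$ that is free from both. Hence $b\sim b'$. In the ordered case the same amalgams are available, since the two orders extend to a common linear order.

\medskip

In the generic partial order, any finite partial order can be substituted for $a$ in $S\cup\{a\}$. So any two points of $P$ have a common strict upper bound in $P$, and also a common incomparable point in $P$. By homogeneity, $a\sim a'$ makes all comparable pairs, or all incomparable pairs, in $P$ equivalent. In either case there is one class.

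\medskip

In the Urysohn space, let $e$ be the minimum of $d$ and the numbers $2\operatorname{dist}(a,s)$ for $s\in S$. Distances within $P$ are at most $e$. Any finite metric space with integer distances at most $e$ can be substituted for $a$ in $S\cup\{a\}$. A triangle with sides $\operatorname{dist}(a,a')$, $\operatorname{dist}(a,a')$ and $1$ shows that points of $P$ at distance $1$ are equivalent. Any two points of $P$ are joined in $P$ by a path with steps of length $1$, so there is one class.
\end{proof}

For the last item we use two results on a finitely homogeneous structure with a simple theory, where independence means non-forking in $M^{\eq}$.
\begin{itemize}
\item The theory is \emph{one-based}: any two sets $A$ and $B$ are independent over $\acl^{\eq}(A)\cap\acl^{\eq}(B)$. This is due to Baldwin, Freitag and Mutchnik~\cite{BFM24}.
\item If such a theory is one-based, then it is \emph{trivial}: three sets that are pairwise independent over a base are jointly independent over it. See Koponen~\cite{Kop17}, where this is assembled from results of Macpherson, of Hart, Kim and Pillay, and of de~Piro and Kim.
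\end{itemize}
These two results are not used anywhere else in the paper.

\begin{proposition}[Theorem~\ref{thm:examples}\ref{ex:simple}]\label{prop:simple}
Every finitely homogeneous structure with a simple theory is semidistributive.
\end{proposition}

\begin{proof}
View elements of $\cL$ as algebraically closed subsets of $M^{\eq}$. Suppose that $A\cap C=A\cap D=E$, and put $Z=C\cap D\supseteq E$. By one-basedness, $A$ is independent over $E$ from each of $C$ and $D$, and $C$ is independent from $D$ over $Z$. By base monotonicity, $A$, $C$ and $D$ are pairwise independent over $Z$.

By triviality, $A$ is independent from $C\cup D$ over $Z$. It is also independent from $Z$ over $E$, so by transitivity it is independent from $C\cup D$ over $E$. Therefore $A\cap\acl^{\eq}(C\cup D)=E$.
\end{proof}

\section{Counting composition factors with order variables}\label{sec:orders}

In~\cite{CT24}, additional orders are used to break the symmetries of a type. An extremely amenable subgroup does the same for us, and turns the proof of finite length into a count.

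For a smooth module $N$ over a group $H$, let $N_H\df N/\spn\{hv-v\mid h\in H,\ v\in N\}$. The next lemma is close to the duality arguments that Evans~\cite{Eva26} uses for Ramsey structures.

\begin{lemma}\label{lem:coinv}
If $H$ is extremely amenable, then $N\mapsto N_H$ is exact on smooth $H$-modules.
\end{lemma}

\begin{proof}
Right exactness always holds. Let $K\subseteq N$ be a submodule, and let $v\in K$ be non-zero in $K_H$. There is then an $H$-invariant additive character $\chi\colon K\to\mathbb{R}/\mathbb{Z}$ with $\chi(v)\ne0$.

The characters of $N$ that extend $\chi$ form a compact $H$-invariant set, which is non-empty because $\mathbb{R}/\mathbb{Z}$ is divisible. The action on this set is continuous because $N$ is smooth. A fixed point is a character of $N_H$ that does not vanish at $v$. So $K_H\to N_H$ is injective.
\end{proof}

\begin{proposition}[Theorem~\ref{thm:bound}, general bound]\label{prop:upper}
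Under the hypotheses of Theorem~\ref{thm:bound}, the length of $\FF[X]$ is at most the number of $H$-orbits of pairs $(x,A)$ with $A\le\supp x$.
\end{proposition}

\begin{proof}
An open subgroup of an extremely amenable group is extremely amenable~\cite{BPT13}. This applies to each $H_A\df H\cap G_A$. Define
\[
  d(N)\df\sum_A\dim\bigl(T_A(N)\bigr)_{H_A},
\]
where $A$ runs over representatives of the $H$-orbits on $\cL$. By Proposition~\ref{prop:exact} and Lemma~\ref{lem:coinv}, $d$ is additive on short exact sequences. By Lemma~\ref{lem:blocks}, $d(\FF[X])$ is the number of orbits in the statement.

It remains to show that $d(Q)\ge1$ for every composition factor $Q$. Take $A$ of maximal height in $\Sigma(Q)$. By Lemma~\ref{lem:top}, all $H_A$-orbits in the non-zero space $T_A(Q)$ are finite. By extreme amenability they are singletons. Thus $(T_A(Q))_{H_A}=T_A(Q)\ne0$.
\end{proof}

The lower bound below uses alternating sums over cubes, which also underlie the arguments of~\cite{BFKM24,YBK26}.

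\begin{proposition}[Theorem~\ref{thm:bound}, free amalgamation]\label{prop:free}
Let $X$ be an orbit of injective $n$-tuples in the limit of a free amalgamation class in a finite relational language. Then $\FF[X]$ has length between $2^n$ and $2^nn!$. In the generically ordered limit, the length is $2^n$.
\end{proposition}

\begin{proof}
Let $H$ be the automorphism group of the generically ordered limit. Ordered free amalgamation classes are Ramsey classes by the Ne\v set\v ril--R\"odl theorem~\cite{NR83}, so $H$ is extremely amenable by the theorem of Kechris, Pestov and Todor\v cevi\'c~\cite{KPT05}.

By Proposition~\ref{prop:examples}, exactly $2^n$ elements of $\cL$ lie below the support of a tuple in $X$. The group $H$ has $n!$ orbits on $X$ in the unordered case and one in the ordered case. Proposition~\ref{prop:upper} now gives the upper bounds.

\medskip

For the lower bound, fix $x\in X$ and $I\subseteq\{1,\ldots,n\}$. For each $i\in I$ in turn, choose an automorphism that sends $x_i$ to a new point $x_i'$ and fixes all other points used so far. Then, for every $J\subseteq I$, the tuple $x^J$ obtained by replacing $x_j$ with $x_j'$ for $j\in J$ belongs to $X$. Put $v_I\df\sum_{J\subseteq I}(-1)^{|J|}x^J$.

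Let $\pi_J\colon\FF[X]\to\FF[M^J]$ be the coordinate projection. Then $\pi_I(v_I)\ne0$, while $\pi_J(v_I)=0$ whenever $I\not\subseteq J$. List the subsets as $I_1,\ldots,I_{2^n}$ in order of non-decreasing size. The submodules $\bigcap_{s\le t}\ker\pi_{I_s}$, for $0\le t\le2^n$, form a strictly descending chain.
\end{proof}

\section{A permutation module without chain conditions}\label{sec:counter}

In this section we prove Theorem~\ref{thm:counter}. We build an $\omega$-categorical hypergraph with edges of unbounded size that overlap so little that their indicator vectors are linearly independent. The construction is an instance of Hrushovski's predimension method~\cite{Hru88}. Evans, Hubi\v cka and Ne\v set\v ril~\cite{EHN19} used sparse structures of this kind to obtain counterexamples in Ramsey theory.

Here a \emph{hypergraph} is a set of vertices with a family of finite subsets of size at least $4$, called edges. A subset of the vertices carries the edges that it contains. For a finite set $A$ of vertices, put
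\[
  \delta(A)\df 2|A|-\sum_{e\subseteq A}|e|,
\]
where the sum runs over edges. This function is integer-valued and satisfies
\begin{equation}\label{eq:submod}
  \delta(A\cup B)+\delta(A\cap B)\le\delta(A)+\delta(B).
\end{equation}
For a finite $A\subseteq B$, write $A\sqsubseteq B$ if $\delta(D)>\delta(A)$ for every finite $D$ with $A\subsetneq D\subseteq B$. Let $\cC$ be the class of finite hypergraphs in which
\begin{equation}\label{eq:control}
  \delta(D)\ge2+\log_2|D|\qquad\text{for every non-empty subset }D.
\end{equation}
We have $\varnothing\sqsubseteq B$ for every $B\in\cC$. A single edge of any size $k\ge4$ belongs to $\cC$, because $k\ge2+\log_2k$ and its proper subsets $D$ have $\delta(D)=2|D|$.

\begin{lemma}\label{lem:hrushovski}
The following hold for finite hypergraphs.
\begin{enumerate}
\item\label{h:restrict} If $A\sqsubseteq B$ and $C\subseteq B$, then $A\cap C\sqsubseteq C$.
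\item\label{h:trans} The relation $\sqsubseteq$ is transitive.
\item\label{h:amalg} Let $B,C\in\cC$ meet in $A$, with $A\sqsubseteq B$ and $A\sqsubseteq C$. Let $E=B\cup C$ have only the edges of $B$ and of $C$. Then $E\in\cC$, and $B\sqsubseteq E$ and $C\sqsubseteq E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item~\ref{h:restrict}, let $A\cap C\subsetneq D\subseteq C$. Then $A\cap D=A\cap C$, and~\eqref{eq:submod} gives
\[
  \delta(D)-\delta(A\cap C)\ge\delta(A\cup D)-\delta(A)>0.
\]

For item~\ref{h:trans}, let $A\sqsubseteq B\sqsubseteq C$ and $A\subsetneq D\subseteq C$. Using item~\ref{h:restrict}, we get $\delta(D)\ge\delta(D\cap B)\ge\delta(A)$. At least one inequality is strict, because $D\ne A$.

\medskip

For item~\ref{h:amalg}, every $D\subseteq E$ satisfies
\[
  \delta(D)=\delta(D\cap B)+\delta(D\cap C)-\delta(D\cap A).
\]
If $B\subsetneq D$, this gives $\delta(D)-\delta(B)=\delta(D\cap C)-\delta(A)>0$. So $B\sqsubseteq E$, and likewise $C\sqsubseteq E$.

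To check~\eqref{eq:control}, we may assume that $D$ is contained in neither $B$ nor $C$, and that $|D\cap B|\ge|D\cap C|$. By item~\ref{h:restrict} and integrality, $\delta(D\cap C)\ge\delta(D\cap A)+1$. Hence
\[
  \delta(D)\ge\delta(D\cap B)+1\ge2+\log_2\bigl(2|D\cap B|\bigr)\ge2+\log_2|D|.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:hrushovski}, Fra\"iss\'e's theorem for strong embeddings applies to $(\cC,\sqsubseteq)$; see for example~\cite{EHN19}. It gives a countable hypergraph $M$ whose finite subhypergraphs are exactly the members of $\cC$, up to isomorphism, and in which every isomorphism between finite sets $A,A'\sqsubseteq M$ extends to an automorphism. We regard $M$ as a structure with one $k$-ary relation for each edge size $k$.

\begin{proposition}[Theorem~\ref{thm:counter}]\label{prop:counter}
The structure $M$ is transitive and $\omega$-categorical. Over every field $\FF$, the module $\FF[M]$ contains an infinite direct sum of non-zero submodules.
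\end{proposition}

\begin{proof}
A singleton has $\delta=2$, and every larger set has $\delta\ge3$ by~\eqref{eq:control}. So $\{a\}\sqsubseteq M$ for every vertex $a$, and $\Aut(M)$ is transitive.

Let $S$ be the set of entries of an $n$-tuple, and consider the finite supersets $A$ of $S$ that minimize $\delta$. Each satisfies $2+\log_2|A|\le\delta(A)\le2n$, so $|A|\le4^n$. A largest one satisfies $A\sqsubseteq M$. The orbit of the tuple is therefore determined by the isomorphism type of a hypergraph on at most $4^n$ vertices with $n$ marked points. There are finitely many of these, so $\Aut(M)$ is oligomorphic.

\medskip

For an edge $e$, let $1_e\df\sum_{a\in e}a\in\FF[M]$. We claim that these vectors are linearly independent. Let $e_1,\ldots,e_m$ be distinct edges, with $m\ge1$, and let $A$ be their union. Then
\[
  0<\delta(A)\le2|A|-\sum_{i=1}^m|e_i|.
\]
So the vertices of $A$ lie in fewer than two of these edges on average, and some vertex lies in exactly one. Its coefficient is non-zero in any combination $\sum_ic_i1_{e_i}$ with all $c_i\ne0$. This proves the claim.

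For $k\ge4$, let $K_k$ be the span of the vectors $1_e$ with $|e|=k$. Each $K_k$ is a non-zero submodule, and by the claim the sum $\bigoplus_{k\ge4}K_k$ is direct.
\end{proof}

\begin{remark}
Replace each vertex of $M$ by an infinite equivalence class. The resulting structure $M'$ is $\omega$-categorical and has no algebraicity, and $\FF[M']$ maps onto $\FF[M]$. So weak elimination of imaginaries cannot be dropped from Theorem~\ref{thm:examples}\ref{ex:wei}, even for ascending chains.
\end{remark}

\section{Concluding remarks and open problems}\label{sec:conc}

Theorem~\ref{thm:length} derives the finite length property from a lattice law, uniformly in the field and in the arity. Theorem~\ref{thm:counter} shows that $\omega$-categoricity alone gives no chain condition, even in characteristic zero.

\medskip

Our results do not settle Question~\ref{q:length} for all finitely homogeneous structures. Homogeneous trees are not semidistributive, because the node at which two leaves branch is algebraic over the pair and independent of each leaf. The usual homogeneous languages for trees contain a ternary relation. Is every structure that is homogeneous in a finite binary language semidistributive? A positive answer would settle Question~\ref{q:length} in arity two.

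Our criterion also does not recover the characteristic zero theorem of~\cite{YBK26}. For structures like that of Example~\ref{ex:vector}, the answer depends on the field, so a common generalization would have to take the characteristic into account.

The explicit bound in Theorem~\ref{thm:bound} requires an extremely amenable oligomorphic subgroup, whereas Theorem~\ref{thm:length} does not. Is the length of $\FF[M^n]$ bounded independently of $\FF$ for every semidistributive $M$? In the other direction, does the existence of such a subgroup imply the ascending chain condition without any assumption on $\cL$?

\end{document}
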